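\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Smal}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\dist}{dist}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em,itemsep=3pt,topsep=5pt}
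\title[Sharp asymptotics in Smale's mean value problem]{From thin channels to sharp asymptotics\\in Smale's mean value problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M_n$ be the optimal constant in Smale's mean value inequality for polynomials of degree $n$. Adamczewski and Colbrook gave a geometric proof that $M_n\ge1+\delta$ for all large $n$, and Goel proved that $M_n\to4$, with no rate. The best known upper bound is $4-c/\sqrt n$. We prove that
\[
 M_n=4-(4\pi+o(1))\sqrt{\frac{\log\log\log n}{\log n}}.
\]
A nearly extremal polynomial must have many long channels along the slit of the Koebe domain, on which its derivative is alternately very small and very large. Their total area gives the upper bound. An explicit model that packs such channels optimally, followed by quasiconformal surgery, gives the lower bound.
\end{abstract}
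\maketitle

\section{Introduction}

Smale's mean value problem compares the derivative of a polynomial at a point with the slopes of the chords from that point to the critical points. After affine changes of variable we may take the polynomial to be \emph{normalized}, so that $p(0)=0$ and $p'(0)=1$. For $n\ge2$ put
\[
 \Smal(p)=\min_{p'(c)=0}\left|\frac{p(c)}{c}\right|,\qquad
 M_n=\sup\{\Smal(p):p\text{ normalized},\ \deg p=n\}.
\]
Smale \cite{Smale} showed that $M_n\le4$ and asked whether $4$ could be replaced by $1$. It cannot. The main theorem of Adamczewski and Colbrook \cite{AC}, which develops a counterexample found by GPT-6 Astra, gives $M_n\ge1+\delta$ for some $\delta>0$ and all large $n$. Goel \cite{Goel} has since shown that $M_n\to4$. Section~\ref{sec:previous} lists the known bounds.

This paper determines the gap $4-M_n$ asymptotically.

\subsection{The main result}

The existing lower bounds pass through Runge's theorem and do not control the degree. The existing upper bounds leave room for $4-M_n$ to decay like a power of $n$. The true decay is much slower. Write
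\[
 \Lambda_n=\sqrt{\frac{\log\log\log n}{\log n}}.
\]

\begin{theorem}[Sharp asymptotics]\label{thm:main}
As $n\to\infty$,
\[
 M_n=4-(4\pi+o(1))\Lambda_n.
\]
That is, let $\kappa>0$ and let $n$ be sufficiently large. Then some normalized polynomial $p_n$ of degree $n$ satisfies $\Smal(p_n)\ge4-(4\pi+\kappa)\Lambda_n$, and every normalized polynomial $p$ of degree $n$ satisfies $\Smal(p)\le4-(4\pi-\kappa)\Lambda_n$.
\end{theorem}

\begin{proof}
The assertion is equivalent to $\log(4/M_n)\sim\pi\Lambda_n$. The two inequalities are Theorems~\ref{thm:upper} and~\ref{thm:lower}.
\end{proof}

Thus the margin $\delta$ of \cite{AC} can be replaced by $3-(4\pi+o(1))\Lambda_n$, and this is optimal. Since $M_n<4$ for each $n$ \cite{BMN}, we can also invert the formula. As $d\downarrow0$, the least degree $n$ with $M_n\ge4-d$ is
\[
 \exp\Bigl((16\pi^2+o(1))\,d^{-2}\log\log(1/d)\Bigr).
\]
We do not make the $o(1)$ terms explicit.

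\subsection{The mechanism}

The following heuristic explains the formula. It is not used in the proofs. Suppose that $\Smal(p)=4e^{-\eps}$, and put $T=\log n$ and $\lambda=\log\log T$. After rescaling, the inverse branch of $p$ at $0$ is close to the Koebe function
\[
 k(\zeta)=\frac{\zeta}{(1-\zeta)^2},\qquad k(\D)=\C\setminus(-\infty,-1/4].
\]
In the coordinate $\log\zeta$, all other sheets of $p$ must fit into a region of area $2\pi\eps$ along the slit.

Across this thin region, $\log p'$ has to grow from size $1$ to size about $\log T$. A holomorphic function can do this only by oscillating. One oscillation of period $\ell$ needs depth $\lambda\ell/(2\pi)$, and so uses area $\lambda\ell^2/(2\pi)$.

Each oscillation starts a channel where $p'$ is tiny and $p$ is almost constant. The channel ends at a critical point whose value has modulus about $1$, so it must run to the tip $-1/4$. Between two such channels runs one where $p'$ is huge. If the oscillation is at distance $\theta$ from the tip, the degree forces each of its two channels to have area at least $\pi\theta^2/T$. Its total cost is therefore at least
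\[
 \frac{\lambda\ell^2}{2\pi}+\frac{2\pi\theta^2}{T}\ge2\ell\theta\sqrt{\lambda/T}.
\]
Summing around the circle gives $2\pi\eps\ge2\pi^2\sqrt{\lambda/T}$. Equality requires periods proportional to $\theta$, and our construction uses this spacing.

\subsection{Relation to earlier constructions}

Several ingredients come from earlier work.
\begin{enumerate}
\item The plan of the lower bound is that of Goel \cite{Goel}. He takes a function that is large on the boundary except near finitely many points, and sends those points to the tip of the slit by a univalent map built from logarithms. He also obtains injectivity from the sign of the imaginary part of a derivative. Our points are unequally spaced, our channels have prescribed finite moduli, and we separate them by gaps rather than slits. The gaps control the degree.
\item Adding a high power to a holomorphic model goes back to the GPT-6 Astra construction described in \cite{AC}. Reading the new critical values off the critical-point equation is taken from \cite{AC}. We replace polynomial approximation by quasiconformal interpolation in a thin collar, a standard device; compare \cite{Bishop}.
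\item The upper bound works on a component of $\{|p(z)/z|<L\}$, a domain also used in \cite{AC,JN}. Its length--area estimates are in the tradition of the Denjoy--Carleman--Ahlfors theorem.
\end{enumerate}

\subsection{Outline}\label{subsec:tools}

Section~\ref{sec:upper} proves the upper bound. Section~\ref{sec:model} defines a holomorphic model, Section~\ref{sec:geometry} embeds its domain, and Section~\ref{sec:transfer} converts it into polynomials. Sections~\ref{sec:model}--\ref{sec:transfer} are independent of Section~\ref{sec:upper} and have their own notation.

We write $\D$ for the unit disk and $\T$ for its boundary. Hyperbolic metrics have curvature $-1$. Thus the density is at most $2/\dist(\cdot,\text{boundary})$, and it equals $\pi/w$ on the midline of a strip of width $w$. In a simply connected domain, the Green function of two points at distance $d$ is $\log\coth(d/2)\ge2e^{-d}$. We use the classical distortion theorems \cite{Duren}, the Hardy--Littlewood radial maximal theorem in $H^2$, and the following results.

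\begin{enumerate}[label=\textup{(T\arabic*)},leftmargin=2.8em]
\item \emph{Beurling's estimate} \cite[Section~IV.5]{GM}. Let $O$ be a Jordan domain, $E$ a finite union of boundary arcs, and $\sigma$ an arc from $z\in O$ to $\partial O$. Suppose that, in some conformal metric, $O$ has area $\mathsf a$ and all curves in $O$ from $\sigma$ to $E$ have length at least $\ell$. Then the harmonic measure of $E$ at $z$ is at most $(8/\pi)\exp(-\pi\ell^2/\mathsf a)$.
\item \emph{The measurable Riemann mapping theorem} \cite[Chapter~5]{AIM}. Every $\mu$ with $\|\mu\|_\infty<1$ is the Beltrami coefficient of a quasiconformal map, unique up to conformal maps. The solution on $\C$ fixing $0$ and $1$ depends holomorphically on $\mu$. Every quasiregular map is a quasiconformal map followed by a holomorphic one.
\item \emph{H\"older bounds} \cite{Ahlfors,AIM}. A $K$-quasiconformal map of $\D$ onto itself fixing $0$ is H\"older continuous on $\ol\D$ with exponent $1/K$ and constant $16$ (Mori's theorem). A $K$-quasiconformal map $\phi$ of $\C$ fixing $0$ satisfies $|\phi(z)|\le C_K(|z|/\varrho)^K\max_{|\zeta|=\varrho}|\phi(\zeta)|$ for $|z|\ge\varrho$.
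\item \emph{Hyperbolic distortion} \cite[Theorem~11.2]{Vuorinen}. A $K$-quasiconformal map of $\D$ onto itself sends points at hyperbolic distance $d$ to points at distance at most $K(d+\log4)$. By lifting, the same holds between any two hyperbolic domains.
\end{enumerate}

\subsection{AI disclosure}

This paper was written by an AI model. The proofs use no numerical computation. They have not been refereed or formally verified.

\section{Previous work on the optimal constants}\label{sec:previous}

\subsection{Upper bounds}

Smale obtained the constant $4$ by applying the Koebe quarter theorem to an inverse branch of $p$. Later work gained a term that depends on the degree.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}lll@{}}
\hline
Source & Upper bound for $M_n$ & Order of the gain\\
\hline
Beardon--Minda--Ng \cite{BMN} & $4^{(n-2)/(n-1)}$ & $n^{-1}$\\
Conte--Fujikawa--Lakic \cite{CFL} & $4(n-1)/(n+1)$ & $n^{-1}$\\
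Crane \cite{Crane} & $4-2.263/\sqrt n$ for $n\ge8$ & $n^{-1/2}$\\
Theorem~\ref{thm:upper} & $4-(4\pi-o(1))\Lambda_n$ & $\Lambda_n$\\
\hline
\end{tabular}
\end{center}

Fujikawa and Sugawa \cite{FS} refined the first two bounds. Jatar and Ng \cite{JN0} record Crane's as the best unrestricted bound in large degree.

\subsection{Counterexamples and lower bounds}

Adamczewski and Colbrook \cite{AC} obtain counterexamples from any analytic Jordan domain with an outward normal that returns to it, under a curvature condition. They also express $\sup_nM_n$ as a supremum over locally univalent models. Jatar and Ng \cite{JN} give the same characterization, and another in terms of Blaschke products, and prove that $\sup_nM_n>1.1018$.

Goel \cite{Goel} uses this reduction to prove that $M_n\to4$. He points out that his argument gives no bound for the degree needed to exceed a given number below $4$. Our comparison is with the arXiv version of \cite{Goel}; we have not seen the expanded version to which it refers.

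\section{An upper bound from the area of the channels}\label{sec:upper}

\begin{theorem}[Upper bound]\label{thm:upper}
We have $\log(4/M_n)\ge(\pi-o(1))\Lambda_n$.
\end{theorem}

Put $T=\log n$. Since $\Lambda_n=o(T^{-1/3})$, it is enough to consider a normalized $p$ of degree $n$ with
\[
 \Smal(p)\ge4e^{-\eps},\qquad 0<\eps\le T^{-1/3},
\]
and to prove that $\eps\ge(\pi-o(1))\Lambda_n$. Throughout this section $n$ is large, and all estimates are uniform in $p$ and $\eps$.

\subsection{Comparison with the Koebe function}

Replacing $p(z)$ by $p(\alpha z)/\alpha$, we may assume that $-1/4$ is a critical point whose critical value has least modulus. That modulus is at least $R=e^{-\eps}$. The inverse branch $g$ of $p$ with $g(0)=0$ is therefore univalent on $R\D$ and omits $-1/4$. We first measure area in the metric
\begin{equation}\label{eq:koebe-metric}
 \frac{|\mathrm dz|}{|z|\,|1+4z|^{1/2}},
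\end{equation}
whose pullback by $k$ is $|\mathrm d\zeta/\zeta|$. Put $\rho_0=\log\log T$.

\begin{lemma}[The available area]\label{lem:area}
There are a holomorphic function $\varphi$ on $R\D$ with $g=k\circ\varphi$, and a compact set $\cG\subset R\D$, starlike about $0$, such that:
\begin{enumerate}
\item $\cG$ contains a disk $\{|w|\le1-o(1)\}$;
\item $\varphi(w)/w=1+o(1)$ and $|\log\varphi'(w)|\le\rho_0/2+1$ on $\cG$;
\item $\C\setminus g(\cG)$ has area at most $(2\pi+o(1))\eps$ in the metric \eqref{eq:koebe-metric}.
\end{enumerate}
\end{lemma}

\begin{proof}
The function
\[
 a(w)=\frac{wg'(w)}{g(w)\sqrt{1+4g(w)}}=1+\sum_{j\ge1}a_j(w/R)^j
\]
is holomorphic and has no zeros in $R\D$. Let $\mu$ be area in the metric $|\mathrm dw/w|$, and put
\[
 \cD=\int_{R\D}|a-1|^2\dd\mu=\pi\sum_{j\ge1}|a_j|^2/j.
\]
As $t\to0$, the complement of $g(t\D)$ has area $2\pi\log(1/t)+o(1)$. Since $a-1$ has mean zero on circles, the image of $\{t\le|w|<R\}$ has area $\int|a|^2\dd\mu=2\pi\log(R/t)+\cD+o(1)$. Hence $\C\setminus g(R\D)$ has area $2\pi\eps-\cD$. In particular, $\cD\le2\pi\eps$.

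Define $\varphi$ by $\log(\varphi(w)/w)=\sum_ja_j(w/R)^j/j$. Then $w\varphi'/\varphi=a$, so $g=k\circ\varphi$ near $0$, and hence everywhere. For $|w|=Re^{-y}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:pointwise}
 |a(w)-1|\le\frac{\sqrt\eps}{y},\qquad
 \left|\log\frac{\varphi(w)}w\right|^2\le2\eps\log\frac1{1-e^{-2y}}.
\end{equation}
Set
\[
 \cG=\{w:|w|\le Re^{-\eps^2},\ |\log a(tw)|\le\rho_0/2\text{ for }0\le t\le1\}.
\]
Properties (i) and (ii) follow from \eqref{eq:pointwise}.

Let $y_1(\theta)\le2\sqrt\eps$ be the largest $y$ with $|a(Re^{-y+i\theta})-1|\ge1/2$, or $0$ if there is none. By the radial maximal theorem, the set $\{y_1\ge y\}$ has measure at most $C\int|a(Re^{-y+i\theta})-1|^2\dd\theta$. Integration in $y$ gives $\int y_1\dd\theta\le C\cD$. The distortion theorems for $g$, and for the zero-free univalent function $1+4g$, give $|\partial_y\log a|\le C/y$ for $y\le1$. Thus $|\log a|\le\rho_0/2$ whenever $y\ge e^{-c\rho_0}y_1(\theta)$. The set $\cB=R\D\setminus\cG$ therefore satisfies
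\[
 \mu(\cB)\le2\pi\eps^2+Ce^{-c\rho_0}\eps=o(\eps).
\]
Finally, the area of $\C\setminus g(\cG)$ is
\[
 2\pi\eps-\cD+\int_{\cB}|a|^2\dd\mu
 \le2\pi\eps-\cD+\bigl(\sqrt{\cD}+\sqrt{\mu(\cB)}\bigr)^2
 =(2\pi+o(1))\eps.\qedhere
\]
\end{proof}

Fix a small $\eta>0$, on which constants may now depend. Put
\[
 L=\frac4{1+\eta},\qquad r_0=\frac{1+2\eta}{L},\qquad r_1=\frac1\eta,\qquad
 \Delta=\{|z|\le r_0\},\qquad \cA=\{r_0<|z|<r_1\}.
\]
Let $\Omega$ be the component of $\{|p(z)/z|<L\}$ containing $0$. It is simply connected by the maximum principle, and it contains no critical point. So $H=\log p'$, with $H(0)=0$, is holomorphic on $\Omega$. Its real part $u=\log|p'|$ is subharmonic on $\C$. Note that
\begin{equation}\label{eq:exit}
 |p(z)|\ge1+2\eta\qquad(z\in\partial\Omega,\ |z|\ge r_0).
\end{equation}
In the metric \eqref{eq:koebe-metric}, the distance along the slit from $-1/4$ to $-r$ is
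\[
 \vartheta(r)=2\arccos\frac1{2\sqrt r},\qquad \vartheta'(r)=\frac1{r\sqrt{4r-1}}.
\]
The \emph{radial metric} is $\vartheta'(|z|)|\mathrm dz|$ on $\cA$ and zero elsewhere. We write $\|E\|$ for the area of a set $E$ in this metric.

\begin{corollary}[Bounds for the derivative]\label{cor:good}
The continuum $G=g(\cG)$ has the following properties.
\begin{enumerate}
\item $[0,r_1]\subset G$, $|p|<1$ on $G$, and $\|\C\setminus G\|\le(2\pi+o(1))\eps$.
\item $u<\rho_0$ on $G\setminus\Delta$. Moreover $G\cap\cA\subset\Omega$, and $|H|<\rho_0$ on $G\cap\cA$.
\item $u\le Cn$ on $\Delta$, and $u\ge-Cn$ on $\Omega$.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $g\to k$ locally uniformly, $G$ eventually contains any given compact subset of $k(\D)$, and $p\to k^{-1}$ there. So $\cA\setminus G$ lies within $o(1)$ of the negative axis, on which the two metrics agree. This proves (i).

Let $z=g(w)\in G\setminus\Delta$. Since $r_0>1/4$, the point $\varphi(w)$ is bounded away from $-1$, and $|k'(\varphi(w))|\ge c$. Hence $u(z)=-\log|k'(\varphi(w))\varphi'(w)|\le\rho_0/2+C$. At the points $g(tw)$, $0\le t\le1$, the modulus of $p(\cdot)/(\cdot)$ is $|1-tw|^2+o(1)$. By convexity in $t$, this is at most $\max(1,1/r_0)+o(1)<L$. Thus $g([0,w])\subset\Omega$. If also $|z|<r_1$, then $[0,w]$ is bounded away from both $1$ and $-1$, so $|H(z)|\le\rho_0/2+C$. This proves (ii).

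We have $|p'|\le C$ for $|z|\le1/8$. The maximum principle for $p'(z)/z^{n-1}$ outside this disk gives $u\le Cn$ on $\Delta$.

Finally, suppose that $z\in\Omega$ and $|p'(z)|\le\kappa^{n-1}$, where $\kappa<1/2$. Since $p'(z)=\prod_j(1-z/c_j)$, the critical point $c$ nearest to $z$ satisfies $|z-c|\le2\kappa|z|$. Along $[z,c]$ the modulus of each factor at most doubles, so $|p'|\le1$ there. Thus $|p(c)/c|\le(L+2\kappa)/(1-2\kappa)$. For a small $\kappa=\kappa(\eta)$ this contradicts $\Smal(p)\ge4-o(1)$.
\end{proof}

\subsection{Rapid growth forces oscillation}

Let $A_0=\log T/\log\log T$. By the coarea formula and the boundedness of $\cA$, we can choose $A\in[A_0,2A_0]$ with
\begin{equation}\label{eq:level}
 \int_{\{|H|=A\}\cap\Omega\cap\cA}|H/H'|\,|\mathrm dz|\le C.
\end{equation}
We also take $A$ to be a regular value of $|H|$, of $u$, and of $u|_{\partial\Delta}$. Then
\[
 e^A=T^{o(1)},\qquad \lambda:=\log(A/\rho_0)\sim\log\log T.
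\]
Let $Y$ be the component of $\{z\in\Omega\cap\cA:|H(z)|<A\}$ containing the interval $(r_0,r_1)$, and let $Y_1=Y\cap\{|H|>\rho_0\}$. By Corollary~\ref{cor:good}, $Y_1$ is disjoint from $G$.

Fix a smooth function $q\not\equiv0$ with compact support in $(r_0,r_1)$ and $0\le q(r)\le\vartheta(r)-\vartheta(r_0)$. Fix also a smooth decreasing function $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[1+\eta,\infty)$. Constants may depend on these choices. Put
\[
 Q(z)=q(|z|)\chi(|p(z)|),\qquad J=2\int_{r_0}^{r_1}q(r)\vartheta'(r)\dd r.
\]
On $\ol Y$ we have $|\nabla Q|\le Ce^A$. By \eqref{eq:exit}, the set $\Sigma=\partial Y\cap\{Q>0\}$ is an open part of the smooth curve $\{|H|=A\}$. We orient it with $Y$ on the left, so that $\arg H$ increases. The integral
\[
 \cF=\int_\Sigma Q^2\dd\arg H
\]
is a weighted count of the oscillations of $H$.

\begin{proposition}[The cost of growth]\label{prop:growth}
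We have $\|Y_1\|\,\cF\ge(J^2-o(1))\lambda$. In particular, $\cF\ge cT^{1/3}$.
\end{proposition}

\begin{proof}
On $Y$ put $V=\lambda^{-1}\log^+(|H|/\rho_0)\in[0,1]$. Let $\cE=\int_{Y_1}Q^2|\nabla V|^2$, where the integral is with respect to Euclidean area.

For $r_0<r<r_1$, the circle $|z|=r$ surrounds the critical point $-1/4$, so it is not contained in $\Omega$. Follow it from the point $r$ in each direction until it meets $\partial Y$. By \eqref{eq:exit}, the function $(1-V)\chi(|p|)$ falls from $1$ to $0$ along each arc. Hence
\[
 2\le\int_{Y\cap\{|z|=r\}}\bigl(\chi(|p|)|\nabla V|+|\nabla(\chi(|p|))|\bigr)\,|\mathrm dz|.
\]
Multiply by $q(r)\vartheta'(r)$ and integrate in $r$. The second term is $O(e^A)$ and vanishes on $G$, so it contributes $O(e^A\eps)=o(1)$. The Cauchy--Schwarz inequality now gives
\[
 J-o(1)\le(\|Y_1\|\,\cE)^{1/2}.
\]
As $\|Y_1\|\le C\eps$, we have $\cE\ge c/\eps$.

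The function $V$ is harmonic on $Y_1$ and equals $1$ on $\Sigma$. On the rest of $\partial Y_1$, either $V$ or $Q$ vanishes. Green's formula gives
\[
 \cE=\frac{\cF}{\lambda}-2\int_{Y_1}QV\,\nabla Q\cdot\nabla V
 =\frac{\cF}\lambda+O\bigl(e^A\sqrt{\eps\cE}\bigr).
\]
The error is $O(e^A\eps\cE)=o(\cE)$. Thus $\cF\sim\lambda\cE$, and both assertions follow.
\end{proof}

\subsection{Each oscillation produces two long channels}

\begin{proposition}[The cost of the channels]\label{prop:channels}
We have $\|\C\setminus(G\cup Y)\|\ge(1-\eta-o(1))\cF/T$.
\end{proposition}

\begin{proof}
\emph{Cells.} Cut $\Sigma$ at the points where $H=iA$. A piece that begins and ends at such a point is a \emph{cell}. Along a cell, $\arg H$ runs from $\pi/2$ to $5\pi/2$. On any other piece, $\inf Q=0$ and $\arg H$ increases by at most $2\pi$.

On $\Sigma$ we have $\mathrm d\arg H=|H'/H||\mathrm dz|$. By \eqref{eq:level} and the Cauchy--Schwarz inequality, the total variation of $Q^2$ along $\Sigma$ is at most
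\[
 Ce^A\int_\Sigma Q\,|\mathrm dz|\le Ce^A\cF^{1/2}=o(\cF).
\]
Writing $Q_I=\inf_IQ$ for a cell $I$, we obtain
\begin{equation}\label{eq:cells}
 2\pi\sum_IQ_I^2\ge(1-o(1))\cF.
\end{equation}

\smallskip\noindent\emph{Rays.}
For a cell $I$ and $\pi/2<t<5\pi/2$, start at the point of $I$ where $H=Ae^{it}$. Follow the curve $H=\rho e^{it}$, with $\rho$ increasing, for as long as it stays in $\Omega\setminus\Delta$. We call this curve a \emph{ray}. We omit the finitely many $t$ that are arguments of critical values of $H$. The rays are then pairwise disjoint, and they avoid $\ol Y$ after their initial points.

Measure sets of rays by $\mathrm dt$, summed over the cells. Since $\log\rho+it$ is a conformal coordinate, the Cauchy--Schwarz inequality gives the following in any conformal metric. If each ray in a set of measure $\mathsf m$ has a subarc of length at least $\ell$ on which $\rho\le\rho_1$, then these subarcs cover an area of at least
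\begin{equation}\label{eq:length-area}
 \mathsf m\,\ell^2/\log\rho_1.
\end{equation}

We first apply this in the logarithmic metric $|\mathrm dz/z|$. An initial subarc of length $\ell$ stays in $\{r_0<|z|<r_1e^\ell\}$. So the rays whose part with $\rho\le\rho_1$ has logarithmic length at least $\ell$ have measure at most $C(1+\ell)\ell^{-2}\log\rho_1$. Call a ray \emph{tame} if it belongs to none of the three sets given by
\[
 (\rho_1,\ell)=(2A,e^{-3A}),\qquad(T^2,1),\qquad(n^2,T).
\]
The rays that are not tame have total measure at most $T^{o(1)}$. Discard every cell in which they have measure at least $\eta$. This removes at most $T^{o(1)}=o(\cF)$ cells, so \eqref{eq:cells} still holds.

\smallskip\noindent\emph{Channels where $p'$ is small.}
Consider a tame ray from $I$ with $|t-\pi|\le\pi/2-\eta$. On it $u\le-c\rho$, so Corollary~\ref{cor:good}(iii) shows that it ends before $\rho=Cn$. The part with $\rho\le T^2$ has Euclidean length $O(1)$, and $|p'|\le e^{-cA}$ there. The remainder has Euclidean length at most $r_1Te^T$, and $|p'|\le e^{-cT^2}$ there. Hence the ray has an endpoint, and $p$ varies by $o(1)$ along it. Initially $|p|<1+\eta$. By \eqref{eq:exit}, the endpoint lies on $\partial\Delta$.

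The length of this ray in the radial metric is therefore at least $Q_I$. Let $N_I$ be the union of all such rays from $I$. By \eqref{eq:length-area},
\begin{equation}\label{eq:negative}
 \|N_I\|\ge(\pi-3\eta-o(1))\,Q_I^2/T.
\end{equation}
The sets $N_I\cap\cA$ are pairwise disjoint. They avoid $G\cup Y$, because $|H|\ge A$ on them.

\smallskip\noindent\emph{Channels where $p'$ is large.}
In each remaining cell $I$, choose a tame ray with $|t-2\pi|\le1/2$. Its part $\sigma_I$ with $\rho\le2A$ has Euclidean length $O(e^{-3A})$, and $|p'|\le e^{2A}$ on it. Both $z$ and $p(z)$ vary by $o(1)$ along $\sigma_I$. By \eqref{eq:exit} and the compact support of $q$, the ray does not end before $\rho=2A$. It thus reaches a point $z_I$ with $u(z_I)\ge3A/2$.

Let $K$ be the component of the compact set $\{u\le A\}\cup\Delta$ that contains $\Delta$. It contains $G$, $\ol Y$, and every $N_I$. Let $O_I$ be the component of $\C\setminus K$ containing $z_I$.

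We claim that $O_I\ne O_{I'}$ for $I\ne I'$. Suppose otherwise. Choose rays $\gamma\subset N_I$ and $\gamma'\subset N_{I'}$. The set $\sigma_I\cup O_I\cup\sigma_{I'}$ contains an arc from $I$ to $I'$ that avoids $\ol Y\cup\Delta\cup\gamma\cup\gamma'$, apart from its endpoints. Close it by an arc through $Y$. The resulting Jordan curve meets $\partial Y$ only twice: it leaves $Y$ across $I$ and enters $Y$ across $I'$. In the orientation of $\Sigma$, the initial points of $\gamma$ and $\gamma'$ precede these crossings in their cells. So the first lies to the right of the Jordan curve and the second to its left. But the connected set $\gamma\cup\Delta\cup\gamma'$ does not meet the curve. This contradiction proves the claim.

Discard the one cell, if any, for which $O_I$ is unbounded. By the choice of $A$, each other $O_I$ is a Jordan domain with piecewise analytic boundary. We have $u\le A$ on $\partial O_I\setminus\Delta$ and $u\le Cn$ on $\Delta$. Since $u$ is subharmonic and $u(z_I)\ge3A/2$, the harmonic measure of $\partial O_I\cap\Delta$ at $z_I$ is at least $c/n$.

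A subarc of $\sigma_I$ joins $z_I$ to $\partial O_I$. Its distance from $\Delta$ in the radial metric is at least $(1-o(1))Q_I$, because $\vartheta(r)-\vartheta(r_0)$ is bounded below on the support of $q$. Beurling's estimate (T1) gives
\begin{equation}\label{eq:positive}
 \|O_I\|\ge(\pi-o(1))\,Q_I^2/T.
\end{equation}
The sets $O_I$ avoid $K$, and hence $G$, $Y$ and every $N_{I'}$. Add \eqref{eq:negative} and \eqref{eq:positive} over the cells and use \eqref{eq:cells}.
\end{proof}

\subsection{Completing the upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The sets $Y_1$ and $\C\setminus(G\cup Y)$ are disjoint subsets of $\C\setminus G$. Corollary~\ref{cor:good}(i) and the two propositions give
\[
 (2\pi+o(1))\eps\ge\|Y_1\|+(1-\eta-o(1))\frac{\cF}{T}
 \ge\bigl(2J\sqrt{1-\eta}-o(1)\bigr)\sqrt{\frac\lambda T}.
\]
Here $\sqrt{\lambda/T}\sim\Lambda_n$. As $\eta\to0$, we have $\vartheta(r_0)\to0$ and $\vartheta(r_1)\to\pi$. So $\eta$ and $q$ can be chosen to make $J\sqrt{1-\eta}$ arbitrarily close to $2\int_0^\pi\vartheta\dd\vartheta=\pi^2$.
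\end{proof}

\section{A holomorphic model with unequal spacing}\label{sec:model}

We now turn to the lower bound. This section constructs a function on a domain slightly larger than $\D$. It is large near the boundary, and all its critical values have modulus close to $1$.

Fix $0<\delta<1/20$. From now on, constants may depend on $\delta$, and $T\to\infty$ is a real parameter. Put
\[
 A=10\log T,\qquad\lambda=\log A,\qquad\tau=\sqrt{\lambda/T},\qquad
 r=1-e^{-T},\qquad N=\lfloor Ae^T\rfloor.
\]
We identify $\zeta\ne0$ with the point $s=\theta+ix$ of the cylinder $\C/2\pi\mathbb Z$ by
\[
 \zeta=-e^{-is},\qquad |\theta|\le\pi.
\]
Thus $|\zeta|=e^x$, and $k$ sends the point $s=0$ to the tip of the slit.

\subsection{The domain and its boundary coordinate}

\begin{lemma}[Prescribing the spacing]\label{lem:spacing}
There is a finite Blaschke product $\beta$, depending only on $\delta$, with real coefficients, $\beta(0)=0$ and $\beta(\pm1)=1$, that has the following property. For every large $T$ there is an integer $m\asymp\tau T$ such that
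\begin{equation}\label{eq:h}
 |\theta|+\delta\le h(\theta):=\frac{\tau T}{m|\beta'(-e^{-i\theta})|}\le(1+\delta)(|\theta|+\delta)\qquad(|\theta|\le\pi).
\end{equation}
\end{lemma}

\begin{proof}
On $\T$, $|\beta'|$ is the sum of the Poisson kernels of the zeros of $\beta$. The function $1/(|\theta|+\delta)$ is even, positive and continuous on the circle. It is a uniform limit of its Poisson integrals. It is therefore a uniform limit of finite symmetric sums of Poisson kernels with positive rational weights, and we may include the kernel of $0$. Clearing denominators gives $\beta$ and a constant $c_0>0$ such that $c_0/(|\beta'|(|\theta|+\delta))$ lies in $[1+\delta/3,1+2\delta/3]$. Replacing $\beta$ by $\beta^2$ and $c_0$ by $2c_0$ gives $\beta(\pm1)=1$. Take $m=\lfloor\tau T/c_0\rfloor$.
\end{proof}

We will often use the relations
\[
 T^{-1}\le\tau^2=o(1/m),\qquad 1/m=o(\tau),\qquad 1/\tau=o(\sqrt T).
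\]
Define
\[
 b=-\beta^m/A,\qquad X=\{|b|<1\}.
\]
Near the real axis write $\beta=e^{-i\psi(s)}$, where $\psi$ is holomorphic and odd, and real and increasing on the real axis. Then $h=\tau T/(m\psi')$ extends holomorphically to a fixed strip, with uniform bounds. The domain $X$ is a Jordan domain, and its boundary is an analytic $O(\tau)$ perturbation of $\T$.

On the \emph{layer} $\ol X\setminus\D$ we use the coordinate $S=\psi^{-1}(\psi(s)-i\lambda/m)$. Since $\lambda=\tau^2T$,
\begin{equation}\label{eq:S}
 S=s-i\tau h(\theta)+O(\tau^2),\qquad
 \frac{\mathrm dS}{\mathrm ds}=1+O(\tau),\qquad
 b=-e^{-im\psi(S)},\qquad
 \frac{\mathrm db}{\mathrm dS}=-\frac{i\tau T}{h(S)}\,b.
\end{equation}
The boundary $\partial X$ is $\{\Imm S=0\}$. By symmetry, the lines $\theta=0$ and $\theta=\pi$ correspond to $\Ree S=0$ and $\Ree S=\pi$, and $b<0$ on them.

\subsection{Critical values and boundary values}

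Let
\[
 B(b)=\frac{r-b}{1-rb},\qquad \Xi(b)=r^{-N}B(b)^N,\qquad \nu=\frac{N(1-r^2)}r.
\]
Then $r^{-N}\sim e^A=T^{10}$ and $\nu\sim2A$. Define $F$ on $X$ by
\[
 F(0)=0,\qquad F'(\zeta)=-\frac{\Xi'(b)}{\nu}=\frac{(1-b/r)^{N-1}}{(1-rb)^{N+1}},\qquad b=b(\zeta).
\]
Thus $F'(0)=1$. The identity $1-|B|^2=(1-r^2)(1-|b|^2)/|1-rb|^2$ gives
\begin{equation}\label{eq:decay}
 |B(b)|^N\le e^{-A(1-|b|)/4}\qquad(|b|\le1).
\end{equation}
So the closed disk $D_0=\{b:|B(b)|^N\le1/2\}\subset\D$ contains $\{|b|\le1/2\}$. The proper map $b:X\to\D$ has all its critical points in $\D$, where $|b|<1/A$. Hence $X_0=b^{-1}(D_0)$ is a closed Jordan domain with $\ol\D\subset X_0\subset X$.

\begin{proposition}[The holomorphic model]\label{prop:model}
The critical points of $F$ are the solutions of $b=r$. They lie in $X_0$, and $|F|=1+O(1/m)$ at each of them. On $X\setminus X_0$,
\[
 T^9\le|F|\le T^{10},\qquad |F'|\ge1.
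\]
\end{proposition}

\begin{proof}
In the layer, $\zeta$ is locally a function of $b$, with $|\zeta_b|\asymp1/(m|b|)$ and $|\zeta_{bb}|\le C/(m|b|^2)$.

On $\ol\D$ we have $|b|\le|\zeta|^m/A$, so $\log F'=O(A|b|)=O(|\zeta|^m)$. Hence $F(\zeta)=\zeta+O(1/m)$ there. A critical point is joined to $\T$ by a curve on which $b$ decreases from $r$ to $1/A$. The function $\Xi$ decreases from $1$ to $0$ on $[0,r]$. So $F$ changes along this curve by at most $CA/(\nu m)=O(1/m)$.

Now let $\zeta\in X\setminus X_0$, so that $|\Xi(b)|\asymp T^{10}$. The formula for $F'$ gives $|F'(\zeta)|\ge1$. Follow the curve $\arg b=\text{const}$ inwards to a point $\zeta_1$ with $|b|=1/2$. By \eqref{eq:decay}, both $\Xi$ and $F'$ are $O(T^{10}e^{-A/8})=O(T^{35/4})$ where $|b|\le1/2$. The same bound therefore holds for $F(\zeta_1)$. Integration by parts along the curve gives
\[
 F(\zeta)=-\frac{\Xi(b)\zeta_b}{\nu}+\frac1\nu\int\Xi\,\zeta_{bb}\dd b+O(T^{35/4}).
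\]
The first term has modulus comparable to $T^{10}/(Am)=T^{19/2+o(1)}$. By \eqref{eq:decay}, the second is $O(T^{10}/(A^2m))$. The first term dominates.
\end{proof}

\section{The geometry of the channels}\label{sec:geometry}

We next pull every critical point of $F$ to within $O(\tau)$ of $s=0$. Each travels in its own horizontal finger, and the fingers are stacked with gaps between them.

\subsection{Stacking the fingers}

Put $\alpha=(1-\tau)/T$ and $L=\log(1-rb)$, with the principal branch. On the half $0\le\theta\le\pi$ of the layer, define
\[
 \Gamma=(1+i\tau)S+i\tau\delta+\alpha SL.
\]
By \eqref{eq:S},
\begin{equation}\label{eq:Gamma-prime}
 \frac{\mathrm d\Gamma}{\mathrm dS}=1+i\tau+\alpha L+i\tau\gamma(S)\frac{rb}{1-rb},\qquad
 \gamma(S)=\frac{(1-\tau)S}{h(S)}.
\end{equation}
Here $0\le\gamma(\Ree S)\le1$ by \eqref{eq:h}, and $\Ree(rb/(1-rb))\ge-1/2$. Moreover,
\[
 |\gamma(S)-\gamma(\Ree S)|\,|b|\le\frac Cm|b|\log\frac1{|b|}\le\frac Cm|1-rb|.
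\]
Since $|\Imm L|<\pi/2$ and $\alpha=o(\tau)$, it follows that
\begin{equation}\label{eq:monotone}
 \Imm\frac{\mathrm d\Gamma}{\mathrm dS}\ge\frac\tau3.
\end{equation}
Where $\Ree b\le1/2$, we have $L=O(1)$ and
\begin{equation}\label{eq:near-identity}
 \Gamma-s=i\tau(\theta+\delta-h(\theta))+O(\tau^2),\qquad
 \frac{\mathrm d}{\mathrm ds}(\Gamma-s)=O(\tau).
\end{equation}

We join $\Gamma$ to the identity and to its own mirror image. With $C_1=10\max_{\mathbb R}\psi'$, let
\[
 \omega_0=\min\Bigl\{1,\frac{2x}{\tau h(\theta)}\Bigr\},\qquad
 \omega_1=\min\{1,\,C_1m\theta,\,C_1m(\pi-\theta)\}.
\]
If $\omega_0<1$ then $b=o(1)$, and if $\omega_1<1$ then $\Ree b<0$. On the half layer, set
\[
 f(s)=s+\omega_0\bigl(\omega_1\Ree(\Gamma-s)+i\Imm(\Gamma-s)\bigr).
\]
Let $f$ be the identity on $\D$, and extend it by $f(-\ol s)=-\ol{f(s)}$. Since $f$ preserves the lines $\theta=0$ and $\theta=\pi$, this defines a Lipschitz map on $\ol X$.

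For the boundary point $S=t\in[0,\pi]$, write $\xi(t)+iy(t)$ for the value of $f$, and put $v(t)=-\log|1-rb|\in[-\log2,T]$. As $\omega_0=1$ on $\partial X$,
\begin{equation}\label{eq:y}
 y(t)=\tau(t+\delta)+\alpha t\arg(1-rb),\qquad y'(t)\ge\tau/3,
\end{equation}
and
\begin{equation}\label{eq:xi}
 \xi(t)=t\,(1-\alpha v(t))\qquad\text{where }\omega_1=1.
\end{equation}
On the two end arcs where $\omega_1<1$, \eqref{eq:near-identity} gives $\xi(t)=t+O(\tau^2)$ and $\xi'=1+o(1)$, with $\xi(0)=0$ and $\xi(\pi)=\pi$. These arcs have length comparable to $1/m$. Consequently
\begin{equation}\label{eq:xi-range}
 \tau t\le\xi(t)\le t+O(\tau^2),\qquad \xi(t)<\pi\qquad(0\le t<\pi).
\end{equation}

\begin{proposition}[The embedding]\label{prop:embedding}
The map $f$ is a homeomorphism of $\ol X$ onto a closed Jordan domain in $\{x\le\tau(\pi+\delta)\}$. It is $K$-quasiconformal with $K=1+5\delta$, and
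\[
 |Df|\le Ce^T,\qquad |(Df)^{-1}|\le C/\tau.
\]
It sends every critical point of $F$ to within $O(\tau)$ of $s=0$.
\end{proposition}

\begin{proof}
Where $\omega_0=\omega_1=1$, we have $f=\Gamma$, and the derivative bounds follow from \eqref{eq:Gamma-prime} and \eqref{eq:monotone}. Elsewhere \eqref{eq:near-identity} applies. Since $|\theta+\delta-h|\le\delta h$, it gives
\[
 |Df-\mathrm{Id}|\le2\delta+O(m\tau^2)+O(\tau)=2\delta+o(1).
\]
So $f$ is $K$-quasiregular. By \eqref{eq:y} and \eqref{eq:xi-range}, it is injective on $\partial X$, and the greatest height of the image is $y(\pi)=\tau(\pi+\delta)$. By (T2) and the argument principle, $f$ is a homeomorphism onto the region bounded by this image.

At a critical point with $\theta>0$, we have $b=r$. There $S=t+O(e^{-T})$ for a real $t$, and $L=\log(1-r^2)=-T+O(1)$. Thus $f=\Gamma=\tau t+i\tau(t+\delta)+O(1/T)$.
\end{proof}

\subsection{Escaping through the gaps}

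The degree of the final polynomial will depend on how hard it is to reach $f(\partial X)$ from outside. Put
\[
 \eps=\tau(\pi+2\delta),\qquad s_\infty=\pi+i\eps.
\]
Let $U_0$ be the annulus in the cylinder between $f(X_0)$ and its reflection in the line $x=\eps$, and let $d_0$ be its hyperbolic distance. We will show that every point of $f(\partial X)$ is within $T+o(T)$ of $s_\infty$.

Define $\Theta$ by $\Theta(y(t))=\xi(t)$, with $\Theta=\pi$ above height $\tau(\pi+\delta)$. Then $U_0$ contains the band $|x-\eps|<\tau\delta$ and the region
\[
 E=\{\xi+iy:\tau\delta<y\le\eps,\ |\xi|<\Theta(y)\},
\]
which lies outside $f(\ol X)$. By \eqref{eq:y} and \eqref{eq:xi-range},
\begin{equation}\label{eq:cone}
 \Theta(y)\ge(y-\tau\delta)/2.
\end{equation}

Call $t\in[0,\pi]$ a \emph{junction} if $b=1$ there, and a \emph{midpoint} if $b=-1$. These points alternate, and $0$ and $\pi$ are midpoints. At all of them, $y(t)=\tau(t+\delta)$. By \eqref{eq:S}, a junction $t_j$ and an adjacent midpoint $t_*$ satisfy
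\begin{equation}\label{eq:half-cell}
 |t_j-t_*|\asymp1/m,\qquad |y(t_j)-y(t_*)|=(\pi+o(1))\,h(t_*)/T.
\end{equation}

\begin{lemma}[Travel along a gap]\label{lem:gap}
Let $z=\xi_0+iy(t)$, where $0\le t\le\pi$ and $0\le\xi_0\le\xi(t)$. Suppose that $U_0$ contains the disk of radius $\varrho\le1/T$ about $z$. Then, uniformly,
\[
 d_0(z,s_\infty)\le\frac{T\xi_0}{t+\delta}+\frac C\tau\log\frac1\varrho+o(T).
\]
\end{lemma}

\begin{proof}
Let $t_*$ be a midpoint with no junction strictly between it and $t$. If this midpoint is $0$, take instead $t_*=t_1/4$, where $t_1$ is the first junction. Put $y_0=y(t)$ and $y_*=y(t_*)$. Then $|y_0-y_*|\le C/T$ and $y_*-\tau\delta\ge c/T$.

Where $\Ree b\le0$, we have $|\xi'|\le2$. This holds within $c/m$ of $t_*$, so by \eqref{eq:y} the function $\Theta$ is $(6/\tau)$-Lipschitz within $c/T$ of $y_*$. Where $\Ree b>0$, the function $v$ decreases as the parameter moves towards $t_*$. So by \eqref{eq:xi}, $\xi$ decreases at rate at most $2$. Therefore
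\begin{equation}\label{eq:one-sided}
 \Theta(y)\ge\xi_0-6|y-y_0|/\tau
\end{equation}
for $y$ between $y_0$ and $y_*$, and for $y$ up to $c/T$ beyond $y_*$.

We follow a path in four pieces. The first is
\[
 y\longmapsto\max\{0,\xi_0-12|y-y_0|/\tau\}+iy,
\]
with $y$ running from $y_0$ to $y_*$. Its length is $O(1/m)$. We then go horizontally to $iy_*$, vertically to $i\eps$, and horizontally to $s_\infty$. By \eqref{eq:cone}, the third piece has hyperbolic length $O(\log T)$. The fourth has hyperbolic length $O(1/\tau)$.

On the first piece, the distance to $\partial U_0$ is at least $c|y-y_0|$. This follows from \eqref{eq:one-sided} off the imaginary axis, and from \eqref{eq:cone} on it. On the second piece we use the Lipschitz bound near $y_*$. Together with the initial disk, these estimates show that after Euclidean length $l$ along the first two pieces, the distance to $\partial U_0$ is at least $c\min\{1/T,\tau(l+\varrho)\}$. The portion with $l\le T^{-1/4}$ thus has hyperbolic length at most $C\tau^{-1}\log(1/\varrho)+CT^{3/4}$.

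If any of the second piece remains, then $t_*$ is a midpoint, and the remainder has real part at most $t_*-T^{-1/4}/2$. We claim that $E$ contains the rectangle
\[
 |\xi|<t_*-T^{-1/3},\qquad |y-y_*|<\frac{\pi(t_*+\delta)}{2T}.
\]
Indeed, let $t'$ be within $T^{-2}$ of a junction adjacent to $t_*$. By \eqref{eq:y}, \eqref{eq:half-cell} and \eqref{eq:h},
\[
 |y(t')-y_*|\ge\frac{\pi h(t_*)-\pi t_*/2-o(1)}T>\frac{\pi(t_*+\delta)}{2T}.
\]
So a parameter $t'$ whose height occurs in the rectangle is within $O(1/m)$ of $t_*$, and at least $T^{-2}$ from every junction. It satisfies $v(t')\le2\log T$, and hence $\xi(t')>t_*-T^{-1/3}$. This proves the claim.

The remainder lies on the midline of the rectangle, at a distance from its ends much greater than its height. The hyperbolic density there is at most $(1+o(1))T/(t_*+\delta)$, and the Euclidean length is at most $\xi_0$.
\end{proof}

\begin{proposition}[Distance to the boundary curve]\label{prop:distance}
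Every $z\in f(\partial X)$ satisfies $d_0(z,s_\infty)\le T+o(T)$, uniformly.
\end{proposition}

\begin{proof}
By symmetry we may take $z=\xi(t)+iy(t)$ with $0\le t\le\pi$. Write $v=v(t)$, and let $b(t)$ and $L(t)$ denote the values of $b$ and $L$ at $S=t$. On $\ol\D\setminus D_0$, the logarithmic derivative of $B^N$ has modulus at most $CA/|1-rb|^2$. Hence
\begin{equation}\label{eq:collar}
 \dist(b(t),D_0)\ge ce^{-2v}/A.
\end{equation}

\smallskip\noindent\emph{The case $v\le\sqrt T$.}
We claim that $U_0$ contains the disk of radius $\varrho=e^{-3\sqrt T}$ about $z$. Otherwise, join a point of $f(X_0)$ in this disk to $z$ by a segment, and stop when it first meets $f(\partial X)$. Up to symmetry, the stopping point has a parameter $t'$ with $|t'-t|\le3\varrho/\tau$, by \eqref{eq:y}. The preimage of the segment has length at most $C\varrho/\tau$. It follows that $\dist(b(t),D_0)\le Cm\varrho/\tau$, contrary to \eqref{eq:collar}. Lemma~\ref{lem:gap} now gives the result, since $\sqrt T/\tau=o(T)$.

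\smallskip\noindent\emph{The case $v>\sqrt T$.}
Now $t$ is within $e^{-\sqrt T}$ of a junction $t_j$. Put $w=\alpha t_j$, so that $T^{-2}\le w\le\pi/T$. We use $L$ as a coordinate, by solving $b=(1-e^L)/r$ for $S$ near $t_j$. On the unit neighborhood of the rectangle
\[
 \Pi^*=\{-T-5<\Ree L<-\sqrt T/2,\ |\Imm L|<5\},
\]
this makes $S$ a holomorphic function of $L$ with $S-t_j=O(e^{-\sqrt T/2})$. The formula for $\Gamma$ then defines a holomorphic function
\begin{equation}\label{eq:chart}
 \widetilde\Gamma(L)=t_j+iy(t_j)+w\,(L+o(1)).
\end{equation}
By Cauchy's estimate, $\widetilde\Gamma'=w(1+o(1))$ on $\Pi^*$, so $\widetilde\Gamma$ is injective there.

Let $\cD=\log(1-r\ol\D)$ and $\cD_0=\log(1-rD_0)$. Each is the logarithm of a disk that omits $0$, and is therefore convex. Both are symmetric about the real axis and lie in $\{|\Imm L|<\pi/2\}$. On $\Pi^*\cap\cD$, the function $\widetilde\Gamma$ represents $f$. We claim that
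\begin{equation}\label{eq:box}
 \widetilde\Gamma(\Pi\setminus\cD)\subset E,\qquad\text{where }\Pi=\{|\Ree L+v|<2,\ |\Imm L|<2\}.
\end{equation}

By \eqref{eq:chart}, real parts in $\widetilde\Gamma(\Pi)$ lie between $t_j(\tau-3\alpha)>0$ and $t_j$. So any point of $f(\partial X)$ in $\widetilde\Gamma(\Pi)$ has a parameter $t'\in[0,\pi]$, and $|y(t')-y(t_j)|\le3w$. By \eqref{eq:half-cell} and \eqref{eq:h}, $t'$ lies between the midpoints adjacent to $t_j$. There $\arg(1-rb)$ has the sign of $t'-t_j$, so \eqref{eq:y} gives $|t'-t_j|\le3w/\tau$. Next,
\[
 \xi(t')=t_j-wv(t')+O(|t'-t_j|).
\]
This follows from \eqref{eq:xi}, and it also holds on the end arcs, where $|t'-t_j|\ge c/m$. Comparison with \eqref{eq:chart} gives $v(t')\ge v-C/\tau>\sqrt T/2$. Thus $L(t')\in\Pi^*$, and injectivity gives $L(t')\in\Pi\cap\partial\cD$.

It follows that $\widetilde\Gamma(\Pi\setminus\cD)$ avoids the Jordan curve $f(\partial X)$. Each component of $\Pi\setminus\cD$ borders an arc of $\partial\cD$ whose other side is mapped into $f(X)$. So each component is mapped outside $f(X)$, which proves \eqref{eq:box}. As $f$ is injective, we also obtain $\widetilde\Gamma(\Pi\setminus\cD_0)\subset U_0$.

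By \eqref{eq:collar}, $\dist(L(t),\cD_0)\ge ce^{-v}/A$. Move from $L(t)$ a distance $1/10$ directly away from the nearest point of $\cD_0$. By convexity, we may compare with a disk centered at the end of this segment. Its hyperbolic length in $\Pi\setminus\cD_0$ is therefore at most $v+\log A+O(1)$. Then move vertically away from the real axis to a point $L_1$ with $|\Imm L_1|=9/5$. The distance to $\cD_0$ does not decrease, so this costs $O(1)$.

The disk of radius $1/5$ about $L_1$ lies in $\Pi\setminus\cD$. So Lemma~\ref{lem:gap} applies to $\widetilde\Gamma(L_1)$ with $\varrho=T^{-3}$, with parameter $t_j+O(1/m)$, and with $\xi_0=t_j(1-\alpha v)+O(1/T)$. It gives
\[
 d_0(\widetilde\Gamma(L_1),s_\infty)\le T(1-\alpha v)+o(T)=T-v+o(T).
\]
Adding the two distances completes the proof.
\end{proof}

\section{From the model to polynomials of controlled degree}\label{sec:transfer}

\subsection{Attaching a high power}

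The next result needs no lower bound for the derivative inside the domain. This matters because $F'$ is extremely small in the fingers.

\begin{theorem}[Quantitative transfer]\label{thm:transfer}
Fix $\delta>0$, and let $\eta>0$ be sufficiently small. Let $\cK$ be a closed Jordan domain, and let $\Psi$ map its exterior conformally onto $\{|w|>1\}$, fixing $\infty$. Put $\Omega_\eta=\cK\cup\{\log|\Psi|<6\eta\}$, and assume that $\eta\D\subset\cK$ and $\Omega_\eta\subset\eta^{-1}\D$.

Let $F_1$ be holomorphic on $\Omega_\eta$, with $F_1(0)=0$ and $F_1'(0)\ne0$, and put $G=F_1\circ\Psi^{-1}$. Suppose that, for some $\sigma>0$:
\begin{enumerate}
\item $|G|\le\eta^{-\delta/2}$ for $0<\log|w|<6\eta$, and $|G'|\ge\eta^{10}$ for $\eta\le\log|w|\le2\eta$;
\item $|F_1(c)|\ge\sigma|cF_1'(0)|$ at every critical point $c\in\cK$;
\item $|F_1(z)|\ge1+\sigma|zF_1'(0)|$ on $\Omega_\eta\setminus\cK$.
\end{enumerate}
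Then $M_n\ge(1-\eta)\sigma$ for every $n\ge\eta^{-1-\delta}$.
\end{theorem}

\begin{proof}
Choose smooth functions $\chi_1,\chi_2$ of $\log|w|$ with gradients $O(1/\eta)$. Let $\chi_1$ rise from $0$ to $1$ on $[\eta,2\eta]$, and let $\chi_2$ fall from $1$ to $0$ on $[4\eta,5\eta]$. Set $P=F_1$ on $\cK$, and elsewhere
\[
 P(z)=\chi_2\,G(w)+\chi_1\,(e^{-3\eta}w)^n,\qquad w=\Psi(z).
\]
For $\eta\le\log|w|\le2\eta$, the second term has gradient $O(ne^{-n\eta})=O(\eta^{30})$, while $|G'|\ge\eta^{10}$. For $4\eta\le\log|w|\le5\eta$, the first term has gradient $O(\eta^{-1-\delta/2})$, while the derivative of the second has modulus at least $ne^{n\eta}/2$. So $P$ is a local diffeomorphism on these two annuli, and its Beltrami coefficient satisfies $|\mu|\le\eta^{10}$. Elsewhere $P$ is holomorphic.

By (T2), $P=p\circ\phi$, where $p$ is entire and $\phi$ is a quasiconformal map of $\C$ with $\phi(0)=0$ and $\phi'(0)=1$. The behavior at infinity shows that $p$ is a polynomial of degree $n$. Also $p(0)=0$ and $p'(0)=F_1'(0)$.

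The critical points of $p$ are the points $\phi(c)$, where $c$ is a branch point of $P$. Either $c$ is a critical point of $F_1$ with $P(c)=F_1(c)$, or $2\eta<\log|\Psi(c)|<4\eta$. In the second case, as in \cite{AC}, the critical-point equation gives
\[
 P(c)-F_1(c)=-\frac{wG'(w)}n=O(\eta^{\delta/2}).
\]
In both cases, (ii) and (iii) give $|P(c)|\ge\sigma|cF_1'(0)|$.

It remains to compare $\phi(c)$ with $c$. For $|t|\le1/3$, let $\phi_t$ have Beltrami coefficient $t\eta^{-10}\mu$, with $\phi_t(0)=0$ and $\phi_t'(0)=1$. It is $2$-quasiconformal, and conformal on $\eta\D$. The growth theorem gives $|\phi_t(z)|\le4|z|$ for $|z|\le\eta/2$. Since $|c|<1/\eta$, (T3) then gives $|\phi_t(c)/c|\le C\eta^{-2}$. This quotient is holomorphic in $t$ and equals $1$ at $t=0$. The Schwarz lemma at $t=\eta^{10}$ yields $|\phi(c)/c-1|\le C\eta^8$. Hence $\Smal(p/p'(0))\ge(1-\eta)\sigma$.
\end{proof}

\subsection{Completing the construction}

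\begin{theorem}[Lower bound]\label{thm:lower}
We have $\log(4/M_n)\le(\pi+o(1))\Lambda_n$.
\end{theorem}

\begin{proof}
\emph{A conformal embedding.}
Regard $f$ as a map in the $\zeta$-plane. By (T2), there is a $K$-quasiconformal map $W$ of $e^\eps\D$ onto $\D$ such that $W\circ f$ is conformal on $X$ and $W$ is conformal off $f(\ol X)$. Normalize it by $W(0)=0$ and $W(-e^\eps)=-1$. By uniqueness, $W$ commutes with complex conjugation, so $W(e^\eps)=1$. Put
\[
 \Phi=k\circ W\circ f,\qquad\Omega=\Phi(X),\qquad\cK=\Phi(X_0),\qquad F_1=F\circ\Phi^{-1}.
\]
The map $\Phi$ is conformal on $X$. We claim that
\begin{equation}\label{eq:radius}
 |\Phi'(0)|=|W'(0)|\ge e^{-K\eps}.
\end{equation}
For small $\varrho$, put $l=-\log(\varrho|W'(0)|)$. In the logarithmic metric, $W$ maps the annulus $\varrho<|\zeta|<e^\eps$ onto a region of area $2\pi l+O(\varrho)$. It maps each radial segment of the annulus onto a curve of length at least $l-O(\varrho)$. As $W$ is conformal on $\D$, the Cauchy--Schwarz inequality on these segments gives
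\[
 (l-O(\varrho))^2\le\bigl(\log(1/\varrho)+K\eps\bigr)(l+O(\varrho)).
\]
Letting $\varrho\to0$ proves \eqref{eq:radius}. In particular, $\cK\supset\Phi(\D)\supset\frac15\D$ by Koebe's theorem.

By Proposition~\ref{prop:embedding} and Mori's theorem, $W\circ f$ sends each critical point of $F$ to within $O(\tau^{1/K})$ of $-1$. Since $k'(-1)=0$ and $K<2$, every critical point $c$ of $F_1$ satisfies
\begin{equation}\label{eq:tip}
 c=-\tfrac14+O(\tau^{2/K})=-\tfrac14+o(\tau),\qquad |F_1(c)|=1+o(\tau).
\end{equation}
The second estimate is Proposition~\ref{prop:model}. Mori's theorem for $W^{-1}$ gives $1-|W\circ f|\ge c\tau^2$ on $X$. Together with Mori's theorem for $W$ and the bound $|Df|\le Ce^T$, this yields
\begin{equation}\label{eq:holder}
 |\Phi|\le T^2,\qquad|\Phi(\zeta_1)-\Phi(\zeta_2)|\le e^T|\zeta_1-\zeta_2|^{1/2}\qquad\text{on }X.
\end{equation}

\smallskip\noindent\emph{The width of the collar.}
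Extend $W$ by reflection. We have $k(1/\zeta)=k(\zeta)$, and $\cK$ is symmetric about the real axis. So $k$ maps $W(U_0)$ holomorphically into $U=\widehat\C\setminus\cK$, and $k(W(s_\infty))=\infty$. By Proposition~\ref{prop:distance}, (T4) and the Schwarz--Pick lemma, every point of $\partial\Omega$ is within hyperbolic distance $KT+o(T)$ of $\infty$ in $U$.

Let $\Psi$ be the exterior map of $\cK$, so that $\log|\Psi|$ is the Green function of $U$ with pole at $\infty$. Put
\[
 \eta=e^{-(K+\delta)T}.
\]
Then $\log|\Psi|>6\eta$ on $\partial\Omega$. The connected set $\Omega_\eta$ therefore lies in $\Omega$.

\smallskip\noindent\emph{The hypotheses of the transfer.}
Write $G=F\circ Z$, where $Z=\Phi^{-1}\circ\Psi^{-1}$ maps $\{0<\log|w|<6\eta\}$ univalently into $X\setminus X_0$. By Proposition~\ref{prop:model}, $|G|\le T^{10}\le\eta^{-\delta/2}$.

Let $\eta\le\log|w|\le2\eta$, and let $D$ be the disk of radius $\eta/4$ about $w$. The distortion theorem for exterior maps gives
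\[
 |(\Psi^{-1})'(w)|\ge\operatorname{cap}(\cK)(1-|w|^{-2})\ge c\eta.
\]
So $\Phi(Z(D))=\Psi^{-1}(D)$ has diameter at least $c\eta^2$. By the growth theorem, $Z(D)$ has diameter at most $C\eta|Z'(w)|$. Now \eqref{eq:holder} gives $|Z'(w)|\ge c\eta^3e^{-2T}\ge\eta^{10}$. Since $|F'|\ge1$ on $X\setminus X_0$, hypothesis (i) of Theorem~\ref{thm:transfer} holds.

By \eqref{eq:radius}, $|F_1'(0)|\le e^{K\eps}$. So \eqref{eq:tip} gives hypothesis (ii) with $\sigma=4e^{-K\eps-o(\tau)}$. Hypothesis (iii) holds because $|F_1|\ge T^9$ and $|z|\le T^2$ on $\Omega\setminus\cK$.

\smallskip\noindent\emph{The degree.}
Given a large $n$, choose
\[
 T=\frac{\log n}{(1+\delta)(K+\delta)},
\]
so that $n=\eta^{-1-\delta}$. Theorem~\ref{thm:transfer} gives $\log(4/M_n)\le K(\pi+2\delta)\tau+o(\tau)$. Since $\lambda\sim\log\log\log n$ and $K=1+5\delta$,
\[
 \limsup_{n\to\infty}\frac{\log(4/M_n)}{\Lambda_n}\le(1+5\delta)(\pi+2\delta)\sqrt{(1+\delta)(1+6\delta)}.
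\]
Letting $\delta\downarrow0$ proves the theorem, and with it Theorem~\ref{thm:main}.
\end{proof}

\end{document}
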